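\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fsl}{\mathfrak{sl}_2}
\newcommand{\fso}{\mathfrak{so}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\ad}{ad}
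\DeclareMathOperator{\im}{im}

\title[Lefschetz operators modulo rational equivalence]{The Lefschetz standard conjecture modulo rational equivalence for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyper-K\"ahler variety with a Lagrangian fibration. We lift the action of the N\'eron--Severi Lie algebra from the cohomology of $X$ to its Chow motive, under any one of three assumptions: the Picard rank is at least three, the deformation type is a known one, or the fibers are irreducible. In particular $X$ has a Chow--K\"unneth decomposition satisfying hard Lefschetz. The result applies to all Laza--Sacc\`a--Voisin tenfolds and to every hyper-K\"ahler variety of Picard rank at least five.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An ample class $L$ on a smooth projective complex variety $X$ belongs to an $\fsl$-triple $(L,h,\Lambda)$ acting on cohomology. The Lefschetz standard conjecture predicts that $\Lambda$ is algebraic. Ancona, Cavicchi, Laterveer and Sacc\`a \cite{ACLS} proved it for hyper-K\"ahler varieties of Picard rank two with a Lagrangian fibration. They assume the SYZ conjecture, and that the Lagrangian fibrations on all birational models are Ng\^o fibrations with irreducible fibers. Their argument takes place modulo homological equivalence.

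Here we ask for cycles satisfying the $\fsl$-relations \emph{modulo rational equivalence}. This is a much more special property. For the canonical class $K$ of a curve of genus $g$ it forces $\Delta_*K=K\times K/(2g-2)$, which fails for the very general curve of genus $g\geq4$ \cite{GG}. It holds for abelian varieties with a symmetric polarization \cite{Kun}. For hyper-K\"ahler varieties one expects, following Oberdieck \cite{Ob} (see also \cite[Conjecture 1.2]{Kr}), that the whole N\'eron--Severi Lie algebra $\fg_{\NS}(X)$ of \cite{LL} lifts to the Chow ring of $X\times X$.

\begin{theorem}\label{intro}
Let $X$ be a hyper-K\"ahler variety with a Lagrangian fibration $f:X\to B$. Assume that at least one of the following holds:
\begin{enumerate}
\item The Picard rank of $X$ is at least $3$.
\item Some deformation of $X$ contains a prime exceptional divisor. This is so for all known deformation types.
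\item The fibers of $f$ are irreducible.
\end{enumerate}
Then the action of $\fg_{\NS}(X)$ on cohomology lifts to a homomorphism of Lie algebras $\fg_{\NS}(X)\to\CH^*(X\times X)_\bQ$, under which each divisor class acts by the intersection product.
\end{theorem}

Case (3) contains the varieties in the main theorems of \cite{ACLS}. In cases (1) and (2) the singular fibers are arbitrary. The main applications are as follows.

\begin{corollary}\label{introCK}
For $X$ as in Theorem \ref{intro}, of dimension $2n$, there is a Chow--K\"unneth decomposition $\fh(X)=\bigoplus\fh^i(X)$ such that every divisor class maps $\fh^i(X)$ to $\fh^{i+2}(X)(1)$, and every ample class $L$ induces isomorphisms of Chow motives
\[L^i:\fh^{2n-i}(X)\xrightarrow{\ \sim\ }\fh^{2n+i}(X)(i).\]
\end{corollary}

\begin{corollary}\label{introEx}
The conclusions of Theorem \ref{intro} and Corollary \ref{introCK} hold for every hyper-K\"ahler variety of Picard rank at least $5$, and for all LSV tenfolds and their twisted versions.
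\end{corollary}

Like \cite{ACLS}, we use Voisin's idea \cite{Voi} of playing two isotropic classes against each other: the pullback $\beta$ of a hyperplane of $B$, and a relatively ample class $\eta$. Three difficulties appear modulo rational equivalence.
\begin{enumerate}
\item Relative hard Lefschetz only controls the leading term of $\eta$, whereas we need exact relations.
\item Homologically trivial correspondences of $X$ are not known to be nilpotent, so the errors coming from two different fibrations cannot be corrected by the usual lifting arguments.
\item No Poincar\'e sheaf is available on arbitrary singular fibers.
\end{enumerate}
We deal with them as follows.
\begin{enumerate}
\item We use infinitesimal translations along the fibers. They are derivations of the Chow motive, so their commutators with divisors can be computed exactly. In Picard rank two there may be no sections to translate by, and we translate by transcendental classes instead.
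\item The Jacobson--Morozov lemma produces $\Lambda$ from these commutators, provided that one derivation is itself a commutator with $\beta$.
\item This last property follows from a substitute for the Fourier transform, which we build stratum by stratum for every Lagrangian fibration (Theorem \ref{fourier}).
\end{enumerate}

We comment on the scope of the result. One would like Theorem \ref{intro} with none of the three assumptions, and we do not prove this. The remaining case is that of Picard rank two, with reducible fibers, in a hypothetical deformation type without prime exceptional divisors (see Remark \ref{remaining}). We also do not prove that the decomposition is multiplicative. We use three recent results: the construction of the group scheme of a Lagrangian fibration \cite{dCKS}, the SYZ conjecture \cite{EM}, and the theorem that the base is a projective space \cite{OA,Liu}.

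The conclusion of Theorem \ref{intro} is due to Oberdieck \cite{Ob} for Hilbert schemes of K3 surfaces; see \cite{NOY} for the resulting decomposition and \cite{Kr} for Fano varieties of lines. Rie\ss\ \cite{Ri2} used isotropic classes to prove Beauville's weak splitting property. Fourier transforms were used to decompose the relative motives of compactified Jacobians by Maulik, Shen and Yin \cite{MSY}. Modulo homological equivalence, the Lefschetz standard conjecture is known for the types K3$^{[n]}$ \cite{ChM}, OG10 \cite{HS} and generalized Kummer \cite{WW}.

\subsection*{Organization of the paper}
Section \ref{S:conv} fixes conventions, and Section \ref{S:main} states the main theorem and the results that we quote. Section \ref{S:crit} gives a criterion for the existence of two commuting $\fsl$-triples. Section \ref{S:fourier} contains the substitute for the Fourier transform, and Section \ref{S:der} constructs the derivations. Picard rank two is treated in Section \ref{S:two} and higher rank in Section \ref{S:high}. The corollaries are proved in Section \ref{S:app}.

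\section{Conventions}\label{S:conv}

\begin{enumerate}
\item \textbf{Varieties and coefficients.} We work over $\bC$. Chow groups, Picard groups and cohomology have rational coefficients.

\item \textbf{HK.} A HK is a projective hyper-K\"ahler manifold $X$, of dimension $2n$. We write $q$ for the Beauville--Bogomolov form and $\rho$ for the rank of $\NS(X)=\CH^1(X)$. A prime exceptional divisor is a prime divisor of negative square.

\item \textbf{Correspondences.} We write $\cA=\CH^*(X\times X)$ for the algebra of correspondences, graded by degree. For $T$ smooth and projective, $\cA_T=\CH^*(X\times X\times T)$ is the algebra of correspondences of $X\times T$ over $T$. Push-forward along $T$ is a map of $\cA$-bimodules $\int:\cA_T\to\cA$. A class $z\in\CH^*(X\times T)$ is identified with multiplication by $z$. A \emph{derivation} is an element $\partial\in\cA_T$ satisfying the Leibniz rule for the small diagonal, as an identity in $\CH^*(X^3\times T)$. Then $[\partial,z]$ is multiplication by $\partial z$.

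\item \textbf{Relative motives.} For $f:X\to B$ we write $R=\CH_*(X\times_BX)$ for the algebra of relative correspondences \cite{CoHa}. Its image in $\cA$ commutes with $f^*\Pic(B)$. For $S$ smooth over $B$ put $R_S=\CH_*(X\times_BX\times_BS)$. We use the category $\DM(B)$ of constructible motives \cite{CD}. For $p:Y\to B$ put $\fh(Y/B)=p_*\bQ$ and, if $p$ is smooth, $M(Y/B)=p_\sharp\bQ$. By \cite{Jin} and adjunction,
\begin{equation}\label{RS}
R_S=\bigoplus_i\Hom\bigl(M(S/B)\otimes\fh(X/B),\fh(X/B)(i)[2i]\bigr).
\end{equation}
By continuity and localization, a morphism in $\DM(B)$ is invertible if it is so at each geometric point. Likewise an endomorphism satisfies a nonzero polynomial over $\bQ$ if it does so at each such point. In that case it has generalized eigenspaces.

\item \textbf{Triples.} Let $(e,h,\Lambda)$ be an $\fsl$-triple in an associative $\bQ$-algebra, with $e$ nilpotent. It generates a finite-dimensional semisimple algebra, so $h$ is diagonalizable with integer eigenvalues. In any module, $\ker e$, $\ker e\cap\im e$ and $\ker e^2$ have weights $\geq0$, $\geq1$ and $\geq-1$ respectively, and vectors of positive weight lie in $\im e$.

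\emph{Morozov's lemma} says that if $e$ is a nilpotent element of an algebra $\mathfrak a$, if $[h,e]=2e$ and if $h\in[e,\mathfrak a]$, then $(e,h)$ extends to a triple in $\mathfrak a$. Its usual proof needs only the nilpotence of $\ad e$. For homogeneous data one can take $\Lambda$ homogeneous.
\end{enumerate}

\section{Statement of the main result}\label{S:main}

The N\'eron--Severi Lie algebra $\fg_{\NS}(X)$ is generated by the Lefschetz triples of the ample classes, acting on $H^*(X)$. By Looijenga--Lunts and Verbitsky \cite{LL}, it is the orthogonal Lie algebra of the sum of $\NS(X)$ and a hyperbolic plane. Its grading is
\[\fg_{\NS}(X)=\NS(X)^\vee\oplus\bigl(\fso(\NS(X))\oplus\bQ h\bigr)\oplus\NS(X).\]
It is generated by $\NS(X)$ and the dual Lefschetz operator of any one class of nonzero square. If $\NS(X)$ is spanned by two isotropic classes, it is $\fsl\times\fsl$.

\begin{definition}
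A HK $X$ has a \emph{Lefschetz lift} if the action of $\fg_{\NS}(X)$ lifts to a graded homomorphism of Lie algebras $\fg_{\NS}(X)\to\cA$ which sends each $v\in\NS(X)$ to multiplication by $v$.
\end{definition}

\begin{theorem}\label{main}
Let $f:X\to B$ be a Lagrangian fibration on a HK. Suppose that $\rho\geq3$, or that some deformation of $X$ contains a prime exceptional divisor, or that the fibers of $f$ are irreducible. Then $X$ has a Lefschetz lift.
\end{theorem}

This is Theorem \ref{intro}. We collect the main results on HK varieties that enter the proof.

\begin{theorem}\label{quoted}
Let $X$ be a HK.
\begin{enumerate}
\item \textup{(\cite{OA,Liu})} The base of a Lagrangian fibration on $X$ is $\bP^n$.
\item \textup{(\cite{EM})} A nonzero isotropic class in $\NS(X)$ which lies in the closure of the movable cone defines a Lagrangian fibration on a birational HK.
\item \textup{(\cite{Ri1})} Birational HK varieties have isomorphic Chow motives, as algebras. The isomorphism is an isometry on $H^2$.
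\item \textup{(\cite{Voi}, together with (2))} If $X$ has a Lagrangian fibration, some class in $\CH^2(X\times X)$ induces an isomorphism $H^{4n-2}(X)\to H^2(X)$.
\item \textup{(\cite{dCKS})} A Lagrangian fibration $f:X\to B$ carries a faithful action $a:P\times_BX\to X$ of a smooth commutative group scheme $P/B$ with connected fibers. The generic fiber of $f$ is a torsor and all stabilizers are affine. At the generic point of a subvariety $Z\subset B$, the abelian quotient of $P$ has dimension at least $\dim Z$.
\item \textup{(\cite[Proposition 4.4]{AR}, \cite[\S2.2]{Ab})} Analytically $P=T^*B/\Pi$, and contraction with an ample class gives $\Pi\otimes\bQ\cong R^1f_*\bQ$.
\end{enumerate}
\end{theorem}

In \cite{EM}, statement (2) is proved for nef classes on compact hyper-K\"ahler manifolds. A class as in (2) is nef on a very general deformation on which it stays algebraic. It is therefore $\bQ$-effective by semicontinuity, and it becomes nef after finitely many flops \cite{MZ}.

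\section{A criterion for two commuting triples}\label{S:crit}

In this section $\eta,\beta\in\NS(X)$ are isotropic and $q(\eta,\beta)=1$.

\begin{proposition}\label{criterion}
Let $T$ be smooth projective of dimension $2d$. Let $\partial,\partial'\in\cA_T$ have degree $d$, let $D,D'\in\CH^{d+1}(X\times T)$, and let $\kappa\in\bQ^\times$. Assume that:
\begin{enumerate}
\item $[\partial,\eta]=D$, $[\partial,\beta]=0$, $[\partial',\beta]=D'$ and $[\partial',\eta]=0$.
\item $\int[\partial,D]=\int[\partial,D']=\kappa\beta$ and $\int[\partial',D]=\kappa\eta$.
\item $\partial\in[\beta,\cA_T]$.
\item There are an integer $m$ and a diagonalizable $\theta\in\cA$ of degree zero, with integer eigenvalues and commuting with $\beta$, such that for $\ad\theta$ the elements $\partial$ and $D$ have weights $-m$ and $m$, and $D'-D$ has only weights $>m$.
\end{enumerate}
Then $\cA$ contains commuting graded triples $(\eta,h_1,\Lambda_1)$ and $(\beta,h_2,\Lambda_2)$, and $h_1+h_2$ acts on $H^i(X)$ by $i-2n$. In particular, if $\rho=2$ then $X$ has a Lefschetz lift.
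\end{proposition}

If $D=D'$, then (4) holds with $\theta=0$ and $m=0$.

\begin{proof}
All data are homogeneous for the degree, and we choose all auxiliary elements homogeneous.

\emph{Step 1: a triple for $\beta$.} Write $\partial=[\beta,b]$. By (1) and (2),
\[\textstyle(\ad\beta)^2\int[b,\partial']=-2\int[\partial,D']=-2\kappa\beta .\]
Take the component of $\theta$-weight zero. Morozov's lemma then gives a triple $(\beta,h_2,\Lambda_2)$ commuting with $\theta$.

\emph{Step 2: leading terms.} Grade $\cA$ and $\cA_T$ by the weights of $(\ad h_2,\ad\theta)$, ordered lexicographically. The elements $\partial$ and $D'$ lie in the kernel and the image of $\ad\beta$. So does $D$, which is a $\theta$-component of $D'$. Also $(\ad\beta)^2\partial'=0$, and $\ad\beta$ is injective in $h_2$-weight $-1$. Hence
\[D,\ D'\geq(1,m),\qquad\partial\geq(1,-m),\qquad\partial'\geq(-1,m),\]
meaning that no smaller weights occur. By (2) we get $\eta\geq(0,2m)$. The element $k=2\kappa^{-1}\int[\partial',\partial]$ is $\geq(0,0)$, and
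\[[k,\eta]=2\eta,\qquad[k,\beta]=-2\beta .\]
Denote by $\flat$ the component in the indicated lowest weight. Then $D^\flat=D'^\flat$, and all these relations hold for the $\flat$-components. The element $\eta^\flat$ commutes with $\beta$ and $h_2$, hence with $\Lambda_2$.

\emph{Step 3: a triple for $\eta^\flat$.} Put $s=[\Lambda_2,\partial^\flat]$. Then
\[[\beta,s]=\partial^\flat,\qquad[\eta^\flat,s]=-[\Lambda_2,D^\flat]=\partial'^\flat .\]
Applying $\ad\Lambda_2$ to $\kappa\beta=\int[\partial^\flat,D^\flat]$ gives
\[\textstyle-\kappa h_2=\int[s,D^\flat]+\int[\partial'^\flat,\partial^\flat].\]
So $y=\kappa^{-1}\int[s,\partial^\flat]$ satisfies
\[\textstyle[\eta^\flat,y]=\kappa^{-1}\int\bigl([\partial'^\flat,\partial^\flat]-[s,D^\flat]\bigr)=k^\flat+h_2=:h_1 .\]
We have $[h_1,\eta^\flat]=2\eta^\flat$. Moreover $y$ has $h_2$-weight zero and commutes with $\beta$, hence with the whole triple of $\beta$. Morozov's lemma in the centralizer of that triple gives a triple $(\eta^\flat,h_1,\Lambda_1)$, with $\Lambda_1$ of weight $(0,-2m)$.

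\emph{Step 4: conjugating $\eta$ to $\eta^\flat$.} The elements $>(0,0)$ form a nilpotent algebra $\mathcal N$. As $k^\flat=h_1-h_2$ is diagonalizable and $k-k^\flat\in\mathcal N$, the element $k$ has generalized eigenprojectors $p_\lambda$. They are congruent modulo $\mathcal N$ to the eigenprojectors $p^\flat_\lambda$ of $k^\flat$. The unit $u=\sum p_\lambda^\flat p_\lambda\in1+\mathcal N$ commutes with $\beta$, since $\beta$ shifts both families of projectors by $-2$. Thus $u\eta u^{-1}$ commutes with $\beta$, has $k^\flat$-weight $2$, and has leading term $\eta^\flat$.

Let $\nu$ be the lowest component of $u\eta u^{-1}-\eta^\flat$. It commutes with $\beta$, so it has $h_2$-weight $w\geq0$ and $h_1$-weight $2+w>0$. Hence $\nu=[\eta^\flat,x]$, with $x\in\mathcal N$ of $k^\flat$-weight zero and commuting with $\beta$. Conjugation by $1+x$ removes $\nu$ and introduces only higher terms. After finitely many steps, $\eta$ is conjugate to $\eta^\flat$ by a unit of degree zero commuting with $\beta$. This gives the two triples.

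On cohomology, $h_1+h_2$ and the grading operator commute, and both are neutral elements for $\eta+\beta$. Their difference is therefore both semisimple and nilpotent, so it is zero. Hence $\Lambda_1+\Lambda_2$ acts as the dual Lefschetz operator of $\eta+\beta$, and the last assertion follows.
\end{proof}

\section{Translations and the Fourier transform}\label{S:fourier}

Fix a Lagrangian fibration $f:X\to B=\bP^n$, a relatively ample class $\eta$, and the group scheme $P$. Let $\tau\in R_P$ be pull-back by the automorphism $(p,x)\mapsto(p,px)$ of $P\times_BX$. For an integer $N$, let $\tau_N$ be the base change of $\tau$ by $[N]:P\to P$.

We will use the following remark several times. Let $U$ be smooth, with all components dominating a subvariety $Z\subset B$. Since $P$ has irreducible fibers, a prime divisor of $P\times_BU$ which does not dominate $Z$ comes from $U$. Hence:
\begin{equation}\label{pic}
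\parbox{0.85\textwidth}{a class in $\Pic(P\times_BU)$ which vanishes over the generic point of $Z$ comes from $U$, and it is zero if it also vanishes on the zero section.}
\end{equation}

On the geometric generic fiber of $f$, choose an origin for which $\eta$ is symmetric. It is unique up to torsion. So the canonical decomposition $\fh(X_{\rm gen})=\bigoplus\fh^i$ of \cite{DM} is defined over $\bC(B)$. So is the multiplication map $[N]$, for $N\equiv1$ modulo a suitable integer.

Let $\ell$ be the Poincar\'e class of $\eta$, that is, the component of $a^*\eta$ in $\fh^1\otimes\fh^1$. Extend it to $P\times_BX$ so that it vanishes on the zero section. By \eqref{pic},
\begin{equation}\label{ell}
[N]^*\ell=N\ell,\qquad\tau_N(\eta)=\eta+N\ell+N^2\ell'
\end{equation}
for some class $\ell'$, where $[N]$ acts on $P$.

\begin{theorem}\label{fourier}
There are finitely many inhomogeneous $\Psi_i,\Phi_i\in R$ such that
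\[\sum_i\Psi_i\Phi_i=1,\qquad\tau=\sum_i\Psi_i\,e^{\ell}\,\Phi_i\quad\text{in }R_P.\]
If the fibers of $f$ are irreducible, then every element of $R$ which vanishes on the generic fiber is nilpotent.
\end{theorem}

\subsection{Invariant cycles}
Let $G$ be a connected commutative algebraic group over an algebraically closed field of characteristic zero, with affine part $G^{\rm aff}$ and abelian quotient $A$. We consider actions with affine stabilizers on projective schemes $W$. A point $w$ fixed by $G^{\rm aff}$ gives a finite orbit map $o_w:A\to W$, and such points exist by Borel's theorem. Every invariant subvariety has dimension at least $\dim A$, with equality only for these orbits.

If $W$ is smooth and connected, then $G\to\mathrm{Alb}(W)$ has affine kernel by the Nishi--Matsumura theorem \cite{Br}. So there are $m>0$ and a morphism
\begin{equation}\label{alb}
\alpha:W\to A\qquad\text{with}\qquad\alpha(gx)=\alpha(x)+m\bar g .
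\end{equation}
We write $\sim$ for algebraic equivalence.

\begin{lemma}\label{invariant}
\begin{enumerate}
\item If $W$ is connected, all the cycles $o_{w*}[A]$ are algebraically equivalent.
\item Let $C$ be an invariant subvariety of an equivariant vector bundle on $W$. Its intersection with the zero section is algebraically equivalent to a combination of invariant subvarieties of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Borel's theorem, applied to the Chow variety, joins any two fixed points of $G^{\rm aff}$ by a connected $G^{\rm aff}$-invariant curve. Its components meet at fixed points. A pointwise fixed component gives an algebraic family of orbits. Any other component has normalization $\bP^1$, with at most two fixed points. If there are two, they give the two standard sections of $G\times^{G^{\rm aff}}\bP^1=\bP(\mathcal O\oplus M)$ over $A$. The line bundle $M$ is homogeneous, so these sections are algebraically equivalent.

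(2) The Gysin map is expressed by Chern classes on the projective completion, and these by first Chern classes on projective bundles \cite[Chapter 3]{Ful}. By equivariant resolution, it is enough to show that an equivariant line bundle $\mathcal L$ on a smooth connected $W$ is algebraically equivalent to an invariant divisor.

By \eqref{alb}, $W=G\times^HW_0$, where $H$ is the preimage of $A[m]$ and $W_0=\alpha^{-1}(0)$. The group $H$ is affine and commutative, so $\mathcal L|_{W_0}$ has a semi-invariant rational section. Its divisor induces an invariant divisor on $W$. This divisor differs from $\mathcal L$ by the pull-back of a homogeneous line bundle on $G/H$, which is algebraically trivial.
\end{proof}

\subsection{One stratum}
Let $Z\subset B$ be a subvariety of dimension $d$, with function field $k$. Let $\nu:Y\to X$ be the functorial resolution of $f^{-1}(Z)_{\rm red}$. The action of $P$ lifts to $Y$. Let $Y_j$ be the components of $Y_{\bar k}$, let $A$ be the abelian quotient of $P_{\bar k}$, and choose orbit maps $o_j:A\to Y_j$. Put $o=\coprod o_j$.

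Let $E=\CH^*(Y_k\times_kY_k)$ be the algebra of correspondences of the smooth projective $k$-scheme $Y_k$. Let $K\in E$ be the generic fiber of the relative correspondence $\nu^*\nu_*$.

\begin{lemma}\label{kernel}
Over $\bar k$ we have $K\sim o_*\,c\,o^*$ for a symmetric rational matrix $c=(c_{jj'})$. If the fibers of $f$ are irreducible and $Z\neq B$, then $K\sim0$.
\end{lemma}

\begin{proof}
The class $\nu^*\nu_*$ is obtained by intersecting the normal cone of $Y\times_XY$ in $Y\times Y$ with the zero section of the pull-back of $T_X$. As $\dim Y=n+d$, the class $K$ has dimension $d$ over $k$.

Local analytic sections of $P$ act on $X$ and $Y$ and preserve this cone. Their action on $T_X$ factors through the group scheme $J$ of $1$-jets of sections of $P$, which is an extension of $P$ by a vector group. So the components of the geometric generic fiber of the cone are invariant under $J_{\bar k}$. This group is connected and commutative, with abelian quotient $A$.

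By Lemma \ref{invariant}(2), $K$ is algebraically equivalent to a combination of invariant subvarieties of dimension $d$. Since $\dim A\geq d$, these are closed orbits, and there are none if $\dim A>d$. Now apply Lemma \ref{invariant}(1) to each $Y_j\times Y_{j'}$. The matrix $c$ is symmetric because $K$ is.

If the fibers are irreducible, there is only one $Y_j$, and $\nu_*1$ is a multiple of $f^*[Z]$. For $Z\neq B$ it follows that $K(1)=0$ on $Y_k$, whence $c=0$.
\end{proof}

Call $\Phi\in R$ an \emph{intertwiner} if $\Phi\tau=e^\ell\Phi$ in $R_P$.

\begin{lemma}\label{intertwiner}
There are a relative correspondence $\Phi_Y$ of $Y$, with generic fiber $\phi\in E$, and an element $x\in E$ such that:
\begin{enumerate}
\item $\nu_*\Phi_Y\nu^*$ is an intertwiner.
\item $K\sim xK\phi K$ over $\bar k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Pic(A\times Y_j)\to\Pic(P_{\bar k}\times Y_j)$ is onto. By \eqref{ell}, $\ell$ lifts to a class $\tilde\ell_j$ of weight one for multiplication on $A$. Such a class is additive in the first variable. With $\alpha_j:Y_j\to A$ as in \eqref{alb}, put $\fl=-\frac1m(\alpha_j\times1)^*\tilde\ell_j$ on $Y_j\times Y_j$. Then
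\begin{equation}\label{equiv}
\fl(py,y')=\fl(y,y')-\ell(p,y'),
\end{equation}
and $\fl$ is algebraically trivial on each $\{y\}\times Y_j$. Both properties are preserved by Galois averaging, so we may assume that $\fl$ is defined over $k$.

Let $U$ be an equivariant resolution of the closure of $\coprod Y_j\times Y_j$ in $Y\times_BY$, with $P$ acting on the first factor. Extend $\fl$ arbitrarily to $U$. By \eqref{pic}, the identity \eqref{equiv} holds on all of $P\times_BU$. Let $\Phi_Y$ be the push-forward of $e^{\fl}$. Then \eqref{equiv} gives $\Phi_Y\tau=e^\ell\Phi_Y$. Since $\nu^*$ and $\nu_*$ commute with $\tau$ and $\ell$, we get (1).

The ample class $o_j^*\nu^*\eta\in\NS(A)$ does not depend on $j$. Indeed the fiber of $f$ is connected, so its orbit maps are all homotopic, and $H^2(A)$ injects into $H^2(P_{\bar k})$. By \eqref{equiv} and the triviality on $\{y\}\times Y_j$, the class $-(o_j\times o_j)^*\fl$ is algebraically equivalent to the Poincar\'e class of this polarization. So $o^*\phi\,o_*$ is algebraically equivalent to a Fourier transform $F$ of $A$, acting diagonally. The correspondence $F$ is invertible \cite{DM} and commutes with $c$.

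The correspondence $o_*$ has a left inverse $r$, because $\alpha_jo_j$ is an isogeny followed by a translation. As $c$ is symmetric, there is a rational matrix $c'$ with $c'c^2=c$. For $x=o_*c'F^{-1}r$ we get
\[xK\phi K\sim o_*\,c'F^{-1}\,c\,F\,c\,o^*=o_*\,c\,o^*\sim K.\]
Averaging $x$ over the Galois group gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{fourier}}
For $Z\subset B$ closed, let $R^Z\subset R$ be the two-sided ideal of classes supported over $Z$. Let $R^{<Z}$ be the sum of the $R^{Z'}$ for $Z'\subsetneq Z$. If $Z$ is irreducible, then $y\mapsto\langle y\rangle:=\nu_*y\nu^*$ defines a surjection $E\to R^Z/R^{<Z}$, and
\[\langle y\rangle\langle y'\rangle=\langle yKy'\rangle .\]
An algebraically trivial element of $E$ has a vanishing tensor power \cite{Voe,Voi94}. So it generates a nilpotent two-sided ideal.

We claim that the intertwiners generate $R$ as a left ideal. If not, there are a simple left $R$-module $S$ and a vector $0\neq v\in S$ killed by all intertwiners. Choose $Z$ minimal with $R^ZS\neq0$. Then $Z$ is irreducible, $R^ZS=S$, and $S$ is a simple module over $R^Z/R^{<Z}$. Nilpotent ideals of this ring therefore kill $S$.

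Take $\phi$ and $x$ from Lemma \ref{intertwiner}. For $y,y'\in E$,
\[\bigl(\langle y\rangle-\langle yx\rangle\langle\phi\rangle\bigr)\langle y'\rangle=\bigl\langle y\,(K-xK\phi K)\,y'\bigr\rangle .\]
The right-hand side lies in a nilpotent ideal, so it kills $S$. Since $R^ZS=S$, the elements $\langle y\rangle$ and $\langle yx\rangle\langle\phi\rangle$ have the same action on $S$. But $\langle\phi\rangle$ is the class of an intertwiner, so it kills $v$. Hence $R^Zv=0$. The vectors killed by $R^Z$ form a submodule, so $R^ZS=0$, a contradiction.

Thus $1=\sum\Psi_i\Phi_i$ with intertwiners $\Phi_i$. Multiplying on the right by $\tau$ gives the required formula.

If the fibers are irreducible, Lemma \ref{kernel} shows that $R^Z/R^{<Z}$ is nilpotent for every irreducible $Z\neq B$. The last assertion follows by noetherian induction. \qed

\medskip
By \eqref{ell}, $\tau_N=\sum\Psi_ie^{N\ell}\Phi_i$ is a polynomial in $N$ with constant term $1$. Its linear coefficient
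\begin{equation}\label{dP}
\partial_P=\sum_i\Psi_i\,\ell\,\Phi_i\in R_P
\end{equation}
has degree zero. It satisfies the Leibniz rule, since each $\tau_N$ is multiplicative, and $\partial_P\eta=\ell$.

\section{Transcendental classes and derivations}\label{S:der}

We keep the notation of Section \ref{S:fourier}, and let $\beta$ be the pull-back of a hyperplane. Fix a smooth projective surface $T$, and let $\pi$ be its transcendental projector \cite{KMP}. For a smooth variety $Y$ put
\[\ft(Y)=\pi\CH^2(Y\times T).\]
The projector $\pi$ kills $\CH^0(Y\times T)$, $\Pic(Y\times T)$ and $\mathcal O^*(Y\times T)\otimes\bQ$. Hence it kills all motivic cohomology of $Y\times T$ in weights $0$ and $1$. By localization and resolution, $\ft(Y)$ is unchanged when $Y$ is replaced by a dense open subset.

In particular $\ft(X)$ can be computed on the generic fiber of $f$. It decomposes as $\bigoplus\ft^i$, where $[N]^*$ acts on $\ft^i$ by $N^i$. We write $z=\sum z_i$ accordingly, and call the elements of $\ft^1$ \emph{linear}.

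\begin{lemma}\label{linear}
Let $z\in\ft(X)$.
\begin{enumerate}
\item The classes $z$ and $z_1$ are cohomologous.
\item We have $z_0=0$ if and only if the push-forward of $z\eta^n\beta^n$ to $T$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology class of $z$ is a morphism $H^2_{\rm tr}(T)\to H^2_{\rm tr}(X)$, and it is determined by its effect on holomorphic forms. The symplectic form $\sigma$ pairs the tangent spaces of the base and of the fibers, so $[N]^*\sigma=N\sigma$. This gives (1).

For (2), note that $\ft^0=\ft(B)=\pi\CH^2(T)$. On the generic fiber $\eta^n$ is a positive multiple of the origin. So $f_*(z\eta^n)$ is a positive multiple of $z_0$.
\end{proof}

Fix $N>1$ such that $[N]:X\dashrightarrow X$ is defined. Let $\Gamma\in R$ be pull-back by the closure of its graph.

\begin{proposition}\label{derivation}
For every linear class $D\in\ft^1$, the element $\partial=\sum\Psi_iD\Phi_i\in\cA_T$ is a derivation of degree one. It satisfies
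\[\partial\eta=D,\qquad\partial\beta=0,\qquad\partial\,\Gamma=N\,\Gamma\,\partial .\]
\end{proposition}

\begin{proof}
View $\ell$ as a morphism $M(P/B)(-1)[-2]\to\fh(X/B)$. It is enough to find
\begin{equation}\label{u}
u:M(B\times T/B)\to M(P/B)(1)[2]\qquad\text{with}\qquad\ell\circ u=D.
\end{equation}
Indeed, by \eqref{RS}, composition with $u$ is a map of $R$-bimodules $R_P\to R_{B\times T}$. By \eqref{dP} it sends $\partial_P$ to $\partial$, and it preserves the Leibniz rule. The graph of $[N]$ is invariant under $(x,y)\mapsto(px,(Np)y)$, so $\tau_j\Gamma=\Gamma\tau_{Nj}$ for all $j$. The coefficient of $j$ gives $\partial_P\Gamma=N\Gamma\partial_P$. All the assertions follow.

\emph{Step 1: a vanishing.} For $C\in\DM(B)$ put
\[H^i(C)=\pi\Hom\bigl(M(B\times T/B),C(2)[i]\bigr).\]
Then $H^4(\fh(Y/B))=\ft(Y)$ for smooth $Y$, and $H^*(\fh(Y/B)(-1))=0$. By resolution, the latter vanishing holds for all $Y$ proper over $B$.

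Suppose that at every point of $B$, the motive $C(1)$ is a shifted Artin motive. By continuity and localization, $C(1)$ is then built from extensions by zero of motives of finite \'etale covers of strata. These are built from motives of proper $B$-schemes. Hence $H^*(C)=0$.

\emph{Step 2: a summand of a relative curve.} Let $\mathcal C\subset X$ be a general complete intersection of $n-1$ hypersurfaces of large degree. It is smooth, and all its fibers over $B$ are curves. Let $r:\fh(X/B)\to\fh(\mathcal C/B)$ be the restriction. On the generic fiber, $r$ is split injective on $\fh^1$. Choose a retraction onto $\fh^1$, and extend it to $s:\fh(\mathcal C/B)\to\fh(X/B)$.

Over a field of characteristic zero, motives of curves generate the bounded derived category of $1$-motives up to isogeny \cite{Or}. There every endomorphism satisfies a nonzero polynomial. So $rs$ has a generalized eigenspace $\mathsf N\subset\fh(\mathcal C/B)$ for the eigenvalue $1$. Its generic fiber is $\fh^1$, and the composite $\bar r:\fh(X/B)\to\mathsf N$ of $r$ with the projection is split surjective.

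Consider the cohomology sheaves $\mathcal H^i$ of the Betti realization of $\mathsf N$. The sheaf $\mathcal H^0$ is a generically trivial summand of $\bQ_B$, so it is zero. By Theorem \ref{quoted}(6), $R^1f_*\bQ$ has no sections with nowhere dense support, so $\bar r$ identifies it with $\mathcal H^1$. The stalks of $\mathcal H^2$ are summands of $H^2$ of curves, hence sums of copies of $\bQ(-1)$. There is no higher cohomology.

\emph{Step 3: the lift.} By \cite{AHP}, $M(P/B)$ has a direct summand $M_1$, compatible with base change. At each point, $M_1$ is the $1$-motive of the semi-abelian quotient of $P$, and its realization is $H_1(P_b)[1]$. Let $C$ be the cone of
\[\bar r\circ\ell:M_1(-1)[-2]\to\mathsf N .\]
By Theorem \ref{quoted}(6) this map is an isomorphism on $\mathcal H^1$. So at each point $C(1)$ is a complex of $1$-motives whose realization is concentrated in one degree and is pure of weight zero. It is therefore a shifted Artin motive, and $H^*(C)=0$ by Step 1.

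Consequently there is $u\in H^4(M_1(-1)[-2])$ with $\bar r\ell u=\bar rD$. The class $\ell u$ is linear, because $\ell$ is generically in $\fh^1\otimes\fh^1$. For a linear class $z$ we have $srz=z$, as one checks on the generic fiber. So $rz$ lies in $H^4(\mathsf N)$, and $z=s\bar rz$. Hence $\ell u=D$, which proves \eqref{u}.
\end{proof}

\section{Voisin's trick and Picard rank two}\label{S:two}

In this section $\rho=2$. We let $\eta$ be the isotropic class with $q(\eta,\beta)=1$. It is relatively ample.

\subsection{The second family of derivations}
The following is the Chow-theoretic form of Voisin's dichotomy \cite{Voi}; compare \cite{Ri1,Ri2}.

\begin{lemma}\label{second}
There are a HK $Y$ with a Lagrangian fibration and an isomorphism of algebras $\gamma:\fh(Y)\to\fh(X)$, isometric on $H^2$, which sends the Lagrangian class of $Y$ to a positive multiple of $\eta$. If $X$ contains a prime exceptional divisor, one can take $Y=X$, with $\gamma$ acting trivially on $\ft(X)$ for every surface $T$.
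\end{lemma}

\begin{proof}
If there is no prime exceptional divisor, the movable cone and the positive cone have the same closure \cite{Ma2}. We then apply Theorem \ref{quoted}(2) and (3).

Let $\Theta$ be prime exceptional. Its reflection exchanges the two isotropic rays. By Theorem \ref{quoted}(3) and \cite{Dr}, we may pass to a birational model on which $\Theta$ is contracted by a morphism $X\to\bar X$, with $\bar X$ normal and projective. The contraction deforms, and $\mathrm{Def}(X)\to\mathrm{Def}(\bar X)$ is a Galois cover with an involution $\iota$ acting on $H^2(X)$ as the reflection \cite[\S3]{Ma1}.

Choose a general algebraic one-parameter polarized deformation of $\bar X$. After base change, lift it to $\mathrm{Def}(X)$, and consider also the $\iota$-translate of this lift. We obtain two smooth proper families with central fiber $X$. Both are modifications of the same projective family along its central fiber, because the very general fiber has Picard rank one. So they are algebraic spaces \cite{Ar}, and they are isomorphic away from the central fiber.

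As in \cite{Ri1}, the graph of this isomorphism specializes to an algebra automorphism $\gamma$ of $\fh(X)$, inducing the reflection on $H^2$. It is the sum of the diagonal and of cycles lying over the singular locus of $\bar X$. These last cycles act by zero on $\ft(X)$, by birational invariance.
\end{proof}

\begin{proposition}\label{package}
Let $T\subset X$ be a smooth complete intersection surface. There are cohomologous classes $D,D'\in\ft(X)$ and derivations $\partial,\partial'\in\cA_T$ with the following properties.
\begin{enumerate}
\item Conditions \textup{(1)} and \textup{(2)} of Proposition \ref{criterion} hold.
\item We have $\partial=\sum\Psi_iD\Phi_i$ and $\partial'=\sum\Psi'_iD'\Phi'_i$, where $\Psi_i,\Phi_i\in\cA$ commute with $\beta$ and $\Psi'_i,\Phi'_i\in\cA$ commute with $\eta$.
\item The map $\varphi:\xi\mapsto\int D\cdot\xi|_T$ is an automorphism of $H^2_{\rm tr}(X)$.
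\item We have $D'_0=0$ and $D'_1=D$. If $X$ contains a prime exceptional divisor, then $D'=D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Restrict the cycle of Theorem \ref{quoted}(4) to $X\times T$ and apply $\pi$. This gives $z\in\ft(X)$ whose cohomology class satisfies (3). On $Y$ we use the relatively ample class $\gamma^{-1}\beta$. Put
\[D'=\gamma\bigl((\gamma^{-1}z)_1\bigr),\qquad D=D'_1 .\]
By Lemma \ref{linear}(1), both are cohomologous to $z$. Lemma \ref{linear}(2), applied on $Y$ and then on $X$, gives $D'_0=0$. If $Y=X$ and $\gamma$ is trivial on $\ft(X)$, then $D'=z_1=D$.

Let $\partial$ be the derivation attached to $D$ by Proposition \ref{derivation}. Let $\partial'$ be the conjugate by $\gamma$ of the derivation attached to $\gamma^{-1}D'$ on $Y$. Only condition (2) of Proposition \ref{criterion} remains to be checked. The three operators appearing there are multiplications by divisor classes, so we may compute in cohomology.

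Write $[D]=\sum D^a\otimes e_a$, for a basis $(e_a)$ of $H^2(T)$. Write $\sum\partial^a\otimes e_a$ for the corresponding K\"unneth component of $\partial$. Each $\partial^a$ is a derivation of $H^*(X)$ of degree zero. By the Fujiki relation,
\[q(\partial^ax,y)+q(x,\partial^ay)=c_a\,q(x,y)\]
for a constant $c_a$. Taking $x=\eta$ and $y=\beta$ gives $c_a=0$.

It follows that the divisor class $\int\partial D=\int\partial D'=\sum(e_a\cdot e_b)\,\partial^aD^b$ is orthogonal to $\beta$. Its product with $\eta$ is
\[\kappa=-\sum(e_a\cdot e_b)\,q(D^a,D^b).\]
So it equals $\kappa\beta$. In the same way $\int\partial'D=\kappa\eta$. Finally, $-\kappa$ is the trace of the composite of the nonzero morphism of polarized Hodge structures $[D]$ with its adjoint. Hence $\kappa\neq0$.
\end{proof}

\begin{proposition}\label{twocases}
If $X$ contains a prime exceptional divisor, or if the fibers of $f$ are irreducible, then $X$ has a Lefschetz lift.
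\end{proposition}

\begin{proof}
We check conditions (3) and (4) of Proposition \ref{criterion}. Condition (3) follows from (4). Indeed, $D$ is then a $\theta$-component of $D'=[\partial',\beta]$, so it lies in $[\beta,\cA_T]$, and so does $\partial=\sum\Psi_iD\Phi_i$. In the first case (4) holds because $D=D'$.

Suppose that the fibers are irreducible. The element $\prod_{i=0}^{2n}(\Gamma-N^i)$ vanishes on the generic fiber, so it is nilpotent by Theorem \ref{fourier}. Let $\theta\in R$ act by $i$ on the generalized eigenspace of $\Gamma$ for $N^i$.

Let $z\in\ft^i$. On a resolution of the graph of $[N]$, the pull-back of $z$ from the target and the pull-back of $N^iz$ from the source agree generically. They therefore agree, by birational invariance of $\ft$. Thus $\Gamma z=N^iz\Gamma$ in $\cA_T$, and $z$ has $\theta$-weight $i$. By Proposition \ref{derivation}, $\partial$ has $\theta$-weight $-1$. Since $D'_0=0$ and $D'_1=D$, condition (4) holds with $m=1$.
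\end{proof}

\subsection{Twists}
It remains to create a prime exceptional divisor. We do so by a Tate--Shafarevich twist; see \cite{Bai} for the cohomology of such twists.

\begin{lemma}\label{twist}
Let $X'\to B$ be a HK of Picard rank two which is the twist of $X$ by an analytic $P$-torsor $Q$ of finite order. If $X'$ has a Lefschetz lift, then so does $X$.
\end{lemma}

\begin{proof}
Let $m$ be the order of $Q$. Then $Q$ is induced from a torsor under the constructible \'etale group $P[m]$, so it is algebraic. There is a morphism $\mu:Q\to P$ with $\mu(p+x)=mp+\mu(x)$. For $N=1+mj$ put $[N]x=j\mu(x)+x$. On each geometric fiber this is multiplication by $N$, for a suitable origin. By \cite{AHP}, applied at each geometric point, the generalized eigenspace of $[N]$ on $M(Q/B)$ for the eigenvalue $1$ maps isomorphically to $\bQ_B$ when $N>1$. We obtain a section $u_0:\bQ_B\to M(Q/B)$.

Each point $x\in Q$ gives an isomorphism from a fiber of $X$ to the fiber of $X'$. Let $\Sigma_N$ be the correspondence over $Q$ given by pull-back under the isomorphism attached to $[N]x$. Let $\eta'$ be the relatively ample isotropic class of $X'$, and put $\lambda_N=\Sigma_N(\eta')\in\Pic(X\times_BQ)$. Since $\Sigma_N=(\mu^*\tau_j)\Sigma_1$, the classes $\Sigma_N^{\pm1}$ and $\lambda_N$ are polynomial in $N$. They satisfy
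\[\Sigma_N\,\eta'=\lambda_N\,\Sigma_N,\qquad[M]^*\lambda_N=\lambda_{MN},\qquad\Sigma_N(x)\,\Sigma_N(x')^{-1}=\tau_N(x-x').\]

Evaluate these identities at $N=0$. The class $\lambda_0$ is invariant under $[M]$. So it comes from $X$ on the generic fiber, and then globally by the argument for \eqref{pic}. The last identity gives $\Sigma_0(x)=\Sigma_0(x')$ over $Q\times_BQ$. Composing $\Sigma_0$ and $\Sigma_0^{-1}$ with $u_0$ therefore gives mutually inverse isomorphisms between $\fh(X'/B)$ and $\fh(X/B)$. They commute with $\beta$ and carry $\eta'$ to $\lambda_0$.

The class $\lambda_0$ is ample on the smooth fibers, and $\lambda_0^{n+1}=0$ in cohomology. So it is a positive multiple of $\eta$. We can thus transport the two commuting triples from $X'$ to $X$, and conclude as at the end of the proof of Proposition \ref{criterion}.
\end{proof}

\begin{proposition}\label{known}
If some deformation of $X$ contains a prime exceptional divisor, then $X$ has a Lefschetz lift.
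\end{proposition}

\begin{proof}
The monodromy group has finite index in $O(H^2(X,\mathbb Z))$ \cite{Ver}. So some parallel transport $\delta$ of a prime exceptional class satisfies $q(\delta,\beta)\neq0$.

The degenerate twistor deformations $X_t$ of $f$ have periods $\sigma+t\beta$. They are K\"ahler and are twists of $X$ by $P$-torsors. Such a twist is projective if and only if the torsor has finite order, and it then has the same Picard rank as $X$ \cite[Theorem A, \S2.2, \S3.1]{Ab}.

Choose $t$ with $q(\sigma+t\beta,\delta)=0$. Then $\NS(X_t)$ contains the hyperbolic plane spanned by $\beta$ and $\delta$, so $X_t$ is projective. A nonzero multiple of $\delta$ is effective on $X_t$ \cite[\S6]{Ma2}. As $q(\delta)<0$, the variety $X_t$ contains a prime exceptional divisor. Apply Proposition \ref{twocases} and Lemma \ref{twist}.
\end{proof}

\begin{remark}\label{remaining}
Proposition \ref{package} holds for every Lagrangian fibration with $\rho=2$. The only obstacle to an unconditional Theorem \ref{main} is the homologically trivial class $D'-D$. We do not know that it vanishes, nor how to construct $\theta$ in general.
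\end{remark}

\section{Higher Picard rank and the end of the proof}\label{S:high}

Now suppose that $\rho\geq3$. Choose an ample class $L$, and let $\eta$ be the isotropic class in $\langle L,\beta\rangle$ with $q(\eta,\beta)=1$. Write $V=\NS(X)=\langle\eta,\beta\rangle\oplus V_0$, where the sum is orthogonal and $V_0$ is negative definite. The obstacle of Remark \ref{remaining} disappears here, because cohomologous divisors are rationally equivalent.

\begin{lemma}\label{special}
There are derivations $\partial_\xi,\partial'_\xi\in\cA$ of degree zero, linear in $\xi\in V_0$, such that for $\xi'\in V_0$
\begin{align*}
\partial_\xi\eta&=\xi,&\partial_\xi\beta&=0,&\partial_\xi\xi'&=-q(\xi,\xi')\beta,&\partial_\xi&\in[\beta,\cA],\\
\partial'_\xi\beta&=\xi,&\partial'_\xi\eta&=0,&\partial'_\xi\xi'&=-q(\xi,\xi')\eta,&\partial'_\xi&\in[\eta,\cA].
\end{align*}
\end{lemma}

\begin{proof}
Deform $X$ algebraically, together with $L$, $\beta$ and a smooth complete intersection surface $T$ of members of $|mL|$. The very general member has Picard rank two and a Lagrangian fibration \cite{Mat}. Apply Proposition \ref{package} to the geometric generic fiber, and specialize all the cycles to $X$ \cite[\S20.3]{Ful}. The map $\varphi$ becomes a Hodge automorphism of $\langle\eta,\beta\rangle^\perp\subset H^2(X)$, so it preserves $V_0$. Put
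\[\textstyle\partial_\xi=\int\partial\cdot\varphi^{-1}(\xi)|_T,\qquad\partial'_\xi=\int\partial'\cdot\varphi^{-1}(\xi)|_T .\]
Since $D$ and $D'$ are cohomologous, we get the first two columns. We also get
\[\partial_\xi=\sum\Psi_i\,\xi\,\Phi_i=\Bigl[\sum\Psi_i\,\partial'_\xi\,\Phi_i,\ \beta\Bigr],\]
and symmetrically for $\partial'_\xi$. This is the last column.

Write $\partial_\xi=[\beta,b]$ with $b$ of degree $-1$. Then $n\beta^{n-1}\partial_\xi=[\beta^n,b]$. In cohomology $\beta^n\xi'=0$, so $\beta^{n-1}\partial_\xi\xi'$ is a multiple of $\beta^n$. Multiplication by $\beta^{n-1}$ is injective on $H^2(X)$, hence $\partial_\xi\xi'\in\bQ\beta$. As in Proposition \ref{package}, $\partial_\xi$ is skew for $q$, and this determines the coefficient. The same argument applies to $\partial'_\xi$.
\end{proof}

\begin{proposition}\label{high}
If $\rho\geq3$, then $X$ has a Lefschetz lift.
\end{proposition}

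\begin{proof}
Apply Proposition \ref{criterion} with $T$ a point and $D=D'$ a nonzero element of $V_0$. We get commuting triples for $\eta$ and $\beta$, spanning a Lie algebra $\mathfrak s=\fsl\times\fsl$.

\emph{Step 1: the leading terms generate $\fg_{\NS}(X)$.} Consider the weights of $(\ad h_1,\ad h_2)$. By Lemma \ref{special}, the weights of $\xi$, $\partial_\xi$ and $\partial'_\xi$ are at least $(1,1)$, $(-1,1)$ and $(1,-1)$ respectively, in each coordinate. Denote by $\flat$ the components of exactly these weights, and put $\eta^\flat=\eta$, $\beta^\flat=\beta$. The commutation relations among $V$, $\partial_\xi$ and $\partial'_\xi$ given by Lemma \ref{special} pass to the $\flat$-components.

The element $\xi^\flat$ generates an $\mathfrak s$-module $W_\xi$, the tensor product of the two standard representations. It contains $\partial_\xi^\flat=-[\Lambda_1,\xi^\flat]$ and $\partial'^\flat_\xi=-[\Lambda_2,\xi^\flat]$. The module $W_\xi\otimes W_{\xi'}$ has four summands, of highest weights $(2,2)$, $(2,0)$, $(0,2)$ and $(0,0)$. The commutator kills the first, because $[\xi^\flat,\xi'^\flat]=0$. It maps the next two into $\mathfrak s$, by the third column of Lemma \ref{special}. The last gives an $\mathfrak s$-invariant element $r_{\xi\xi'}$, which is skew in $\xi,\xi'$.

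Modulo $\langle h_1,h_2\rangle$, the element $r_{\xi\xi'}$ is a multiple of $[\partial^\flat_\xi,\partial'^\flat_{\xi'}]$. So it normalizes $V_0^\flat$, hence also the sum of the $W_\xi$ and the span of the $r_{\xi\xi'}$. Therefore $\mathfrak s$, the $W_\xi$ and the $r_{\xi\xi'}$ span a Lie algebra $\fg\subset\cA$, with
\[\dim\fg\leq6+4(\rho-2)+\tbinom{\rho-2}2=\dim\fso(\rho+2).\]
On cohomology $v^\flat$ acts as $v$, and $\Lambda_1+\Lambda_2$ acts as a dual Lefschetz operator. So the image of $\fg$ contains $\fg_{\NS}(X)$. By dimension, $\fg\cong\fg_{\NS}(X)$.

\emph{Step 2: conjugating $V$ to $V^\flat$.} Grade $\cA$ by the weights of $h_1+h_2$. Suppose that, after conjugation by an element congruent to $1$ modulo positive weights, we have
\[v=v^\flat+c(v)+(\text{higher terms})\qquad(v\in V),\]
with $c(v)$ of weight $2+j$ and $j>0$. The elements of $V$ commute, so $c$ is a $1$-cocycle of the abelian Lie algebra $V^\flat$ with values in $\cA$.

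Let $\partial$ be the conjugate of one of the $\partial_\xi,\partial'_\xi$, and let $\partial^{(j)}$ be its component of weight $j$. In weight $2+j$, the identity $[\partial,v]=\partial v$ reads
\[[\partial^\flat,c(v)]-c(\partial v)=-[\partial^{(j)},v^\flat].\]
The elements $\partial^\flat$ generate $\fso(V)\subset\fg$. So the class of $c$ in $H^1(V^\flat,\cA)$ is $\fso(V)$-invariant.

Now $\cA$ is a sum of finite-dimensional $\fg$-modules, since the root vectors of $\fg$ are nilpotent. Also $V^\flat$ is the nilradical of the parabolic subalgebra attached to the first simple root $\alpha_1$. For an irreducible complex module of highest weight $\lambda$, Kostant's theorem \cite{Ko} says that $H^1$ is the irreducible module of the Levi factor with highest weight $s_{\alpha_1}\cdot\lambda$ (dot action). This weight is positive on every simple coroot adjacent to $\alpha_1$, and there is such a coroot because $\rho\geq3$. Hence $H^1(V^\flat,\cA)$ has no $\fso(V)$-invariants.

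Thus $c(v)=[v^\flat,x]$, with $x$ of weight $j$ and degree zero. Conjugation by $1+x$ increases $j$. After finitely many steps we obtain a unit $u$ of degree zero with $uvu^{-1}=v^\flat$ for all $v\in V$. It acts trivially on cohomology, and $u^{-1}\fg u$ is a Lefschetz lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\rho\geq2$. For $\rho\geq3$ use Proposition \ref{high}. For $\rho=2$ use Propositions \ref{twocases} and \ref{known}.
\end{proof}

\section{Applications}\label{S:app}

\begin{proof}[Proof of Corollary \ref{introCK}]
The lift of the grading element $h$ is diagonalizable. Its eigenvalues are integers in $[-2n,2n]$, since $L^{2n+1}=0$. Let $\fh^i(X)$ be its eigenspace for $i-2n$. The corresponding projectors lift the K\"unneth projectors. Every divisor class has weight $2$, and every ample class belongs to a triple with neutral element $h$. The isomorphisms follow from the representation theory of $\fsl$.
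\end{proof}

In the same way, the commuting triples of $\eta$ and $\beta$ lift the Shen--Yin decomposition \cite{SY} to Chow motives. In \cite{ACLS} it was lifted to homological motives.

\begin{proof}[Proof of Corollary \ref{introEx}]
If $\rho\geq5$, then $\NS(X)$ contains a nonzero isotropic class, by Meyer's theorem. Up to sign and reflections in prime exceptional divisors, this class lies in the closure of the movable cone \cite[\S6]{Ma2}. By Theorem \ref{quoted}(2), a birational model of $X$ has a Lagrangian fibration. That model has a Lefschetz lift by Theorem \ref{main}, and so does $X$ by Theorem \ref{quoted}(3).

Each known deformation type has a member with a prime exceptional divisor: an exceptional divisor of a Hilbert--Chow morphism, or of one of O'Grady's resolutions. The LSV tenfolds \cite{LSV} and their twisted versions, as considered in \cite{ACLS}, are Lagrangian fibrations of OG10-type. So Theorem \ref{main} applies to them.
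\end{proof}

\end{document}
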